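\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Almost everywhere differentiability of the diffusion matrix on smooth families of periodic Lorentz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D(s)$ be the diffusion matrix of a planar periodic Lorentz gas with finite horizon whose scatterers depend smoothly on a parameter $s$. Chernov and Dolgopyat obtained the modulus of continuity $|h|\log(1/|h|)$ for transport coefficients of this kind, and suggested that they may fail to be differentiable. We prove that in every smooth family $D$ is differentiable at Lebesgue almost every parameter. On an open and dense set of parameters it is locally in $W^{1,p}$ for all $p<\infty$. The same holds for the asymptotic variance of every smooth observable. In particular, the graph of $D$ over a one-parameter family is covered by countably many rectifiable curves.
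\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

A point particle moves in the plane with unit speed and bounces elastically off a periodic array of strictly convex scatterers. If the horizon is finite, its displacement $q(t)$ satisfies the Central Limit Theorem \cite{BS,BSC}, and the {\it diffusion matrix}
$$D=\lim_{t\to\infty}\frac{\mathbb E\,[q(t)\otimes q(t)]}{2t}$$
exists. Suppose that the scatterers depend smoothly on a parameter $s$. Is $s\mapsto D(s)$ differentiable?

For smooth uniformly hyperbolic systems such quantities are differentiable (see Gou\"ezel and Liverani \cite{GL}). Singularities can change this. Klages and Dorfman \cite{KDo} found that the diffusion coefficient of a piecewise linear map has a fractal-looking graph, and Keller, Howard and Klages \cite{KHK} bounded its modulus of continuity by $|h|\log^2|h|$. For transversal families of piecewise expanding unimodal maps, de Lima and Smania \cite{dLS} proved that the average of an observable with nonzero variance is not Lipschitz on any set of positive measure.

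For the Lorentz gas, Klages and Dellago \cite{KDe} observed numerically that $D$ is irregular on fine scales as a function of the density of scatterers. Demers and Zhang \cite{DZ} proved H\"older stability of the spectral data under general deformations. The sharpest estimate that we know is due to Chernov and Dolgopyat \cite[Chapter 5]{CD}. They moved one round scatterer, and obtained the modulus $|h|\log(1/|h|)$ for the covariance of the momentum that it receives. They also suggested that this covariance may be nondifferentiable. Their bound is compatible with nowhere differentiability. Recently Canestrari \cite{Ca} proved linear response for a different perturbation, the opening of a small hole.

An {\it observable} $A$ assigns to the free flight from $q\in\partial O$ to $q'\in\partial O'$ a number $A_{O,O'}(q,q',s)$. We require this number to be smooth in $(q,q',s)$ and invariant under lattice translations. The components of the displacement, and of the momentum given to a scatterer, are examples. Let $\mu=\mu_s$ be the smooth invariant probability of the billiard map, and let $A_j$ be the value of $A$ on the $j$-th flight minus its mean. Put
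$$\Gamma_j=\mu(A_0A_j),\qquad V_n(s)=\mu\big((A_1+\dots+A_n)^2\big),\qquad \sigma^2(s)=\sum_{j\in\mathbb Z}\Gamma_j .$$

\begin{theorem}\label{main}
Consider a smooth family of periodic Lorentz gases with finite horizon, parametrized by an open set $P\subset\R^d$, and an observable $A$. Then $\sigma^2$ is differentiable at Lebesgue almost every point of $P$. Moreover, there is an open and dense set $P_0\subset P$ such that
\begin{itemize}
\item[A.] $\sigma^2\in W^{1,p}_{loc}(P_0)$ for every $p<\infty$;
\item[B.] $\sigma^2(s)-\sigma^2(s_0)=O(|s-s_0|)$, locally uniformly in $s_0\in P\setminus P_0$.
\end{itemize}
The same statements hold for the diffusion matrix $D$.
\end{theorem}

No genericity is assumed. The theorem applies, for instance, to discs of radius $s\in(\sqrt3/4,1/2)$ centered on the unit triangular lattice, and to the translations of one scatterer.

\begin{cor}\label{cor}
For every $\epsilon>0$, $D$ coincides with a $C^1$ function outside a set of measure less than $\epsilon$. If $d=1$, the graph of $D$ is covered by countably many rectifiable curves.
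\end{cor}

The corollary is proved in the last section, together with a formula for the derivative.

Our starting point is the idea of de Lima and Smania \cite{dLS}. They split the response into a bounded {\it Tame part} and a {\it Wild part}, and identify the latter with a Birkhoff sum along the singular orbit, multiplied by a transversality factor $J$. A billiard has a whole curve of singular orbits, those tangent to a scatterer. Its Wild part is essentially the integral over this curve of $J$ times the product of two Birkhoff sums, one along the past and one along the future. A two-sided sum of this kind already appears in \cite{CD}. Past and future are functions of the same real variable, so mixing does not make them independent. (Wormell \cite{Wo} studies a related difficulty.) The new step is to prove that they decorrelate for most parameters wherever $J\not\equiv0$.

\section{Families of Lorentz gases}

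\begin{definition}
A {\it smooth family of Lorentz gases} consists of a lattice and finitely many compact convex bodies, with $C^\infty$ boundaries of positive curvature, all depending in a $C^\infty$ way on $s\in P$. The lattice translates of the bodies are the {\it scatterers}, and they are pairwise disjoint. The {\it horizon is finite} if every sufficiently long segment meets the interior of a scatterer.
\end{definition}

Our statements are local, so we keep $s$ in a compact set. Let $\tau_*>0$ bound from below the distance between scatterers. The constants $C,c>0$ and $\vartheta\in(0,1)$ are uniform in $s$ and may change from line to line.

We describe orbits by the directions of their flights, as Bialy and Mironov \cite{BM} do for convex tables. Let $\mathbf n(\theta)=(\cos\theta,\sin\theta)$, and let $q_O(\psi,s)$ be the point of $\partial O$ with outer normal $\mathbf n(\psi)$. Flight $i$ goes from collision $i-1$, on $O_{i-1}$, to collision $i$, on $O_i$. It has length $\tau_i$ and direction $\theta_i$, lifted so that $\theta_{i+1}-\theta_i=2\delta_i\in[0,2\pi]$. By the law of reflection, collision $i$ takes place at
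$$q_i=q_{O_i}\Big(\frac{\theta_i+\theta_{i+1}+\pi}2,s\Big),$$
and $\sin\delta_i$ is the cosine of the angle of incidence. Put
$$b_i=\tfrac12\rho_i\sin\delta_i,$$
where $\rho_i$ is the radius of curvature at $q_i$. The billiard map $T$ preserves $\tilde\mu=b_0\,d\theta_0\,d\theta_1$, which is the usual measure on oriented lines. Its total mass is denoted by $|\tilde\mu|$, so $\mu=\tilde\mu/|\tilde\mu|$.

The {\it clearance} $c_i$ is the minimum of $\sin\delta_i$ and the distance from flight $i$ to the scatterers other than $O_{i-1}$ and $O_i$. A piece of orbit is {\it regular} if its clearances are positive.

Let $\cS$ be the set of rays leaving a scatterer tangentially, modulo the lattice. It is a finite union of circles, parametrized by the direction $x$. In the forward orbit of $x\in\cS$, flight $1$ starts at the point of tangency, so $\theta_1=x$ and $b_0=0$. For $0\le z\le\tau_*/2$ we define $\cS_z$ in the same way, using the curves parallel to the scatterers at distance $z$.

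A function of orbits {\it depends on the times in} $[a,b]$ if it is determined by $O_a,\dots,O_b$ modulo the lattice. On $\cS_z$, we also say that a function depends on the times $\le m$ if it is constant on each interval where the first $m$ flights are regular. The next fact is standard, and we include a proof.

\begin{lemma}\label{close}
If two orbits hit the same scatterers at the times $i-m,\dots,i+m$, then the endpoints of their $i$-th flights are within $C\vartheta^m$ of each other.
\end{lemma}
\begin{proof}
Write $\Delta$ for the difference between the two orbits, $\mathbf n_j=\mathbf n(\theta_j)$, and $Q_j=\langle\Delta q_j,\Delta\mathbf n_j\rangle$. The vector $\mathbf n_{j+1}-\mathbf n_j$ is $2\sin\delta_j$ times the outer normal, and $q_{j+1}-q_j=\tau_{j+1}\mathbf n_{j+1}$. Strict convexity therefore gives
$$Q_{j+1}-Q_j\ge c\,(\sin\delta_j|\Delta q_j|^2+|\Delta\mathbf n_{j+1}|^2).$$
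The component $p_j$ of $\Delta q_j$ orthogonal to $\mathbf n_j$ satisfies $|p_{j+1}-p_j|\le C(\sin\delta_j|\Delta q_j|+|\Delta\mathbf n_{j+1}|)$. By the finite horizon and compactness, there is $N$ such that any $N$ consecutive collisions include one with $\sin\delta_j\ge c$. Hence
$$|Q_j|\le C(p_j^2+|\Delta\mathbf n_j|^2)\le C(Q_{j+N}-Q_{j-N}).$$
So the bounded increasing sequence $a_k=Q_{i+k}-Q_{i-k}$ satisfies $a_{k-N}\le C(a_{k+N}-a_{k-N})$. This forces $a_N\le C\vartheta^m$, and the lines of the two flights are exponentially close. The points where a line enters or leaves a scatterer are $1/2$-H\"older functions of the line.
\end{proof}

We use the following known results \cite[Chapters 4, 5 and 7]{CM}. For the uniformity of the constants with respect to the table see \cite[Appendix A]{CD}, and also \cite{SYZ}. A {\it standard family} $\nu$ is a mixture, with weights $\lambda(dW)$, of probabilities with regular densities on homogeneous unstable curves $W$. Put $Z(\nu)=\int|W|^{-1}d\lambda$.
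\begin{itemize}
\item[(I)] Unstable curves have bounded length and are expanded exponentially. One iterate of $T$ cuts such a curve into at most $C$ smooth pieces, and a piece of length $\epsilon$ has an image of length at most $C\sqrt\epsilon$.
\item[(II)] (Growth Lemma.) Every image $T^n_*\nu$ is a standard family with $Z(T^n_*\nu)\le CZ(\nu)$. Its mass within distance $\epsilon$ of the endpoints of its curves is at most $CZ(\nu)\epsilon$.
\item[(III)] (Coupling Lemma.) If $|G|\le1$ and $G$ is constant on stable manifolds, then
$$|\nu(G\circ T^n)-\nu(1)\mu(G)|\le CZ(\nu)\vartheta^n.$$
\end{itemize}
The Coupling Lemma is usually stated for proper families. The form (III) follows, after enlarging $\vartheta$, because a curve $W$ becomes proper in $O(1+|\log|W||)$ iterates.

The measure $\mu$ is a standard family with $Z\le C$. The rays of $\cS_z$ reach their first collision as a smooth dispersing front. So Lebesgue measure on any arc of $\cS_z$ gives a standard family at that collision. Its density is $O(\sin\delta_1)$, which is summable over the homogeneity strips, and again $Z\le C$.

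\begin{lemma}\label{mix}
Let $\nu$ be $\mu$, or the unnormalized Lebesgue measure on an arc of $\cS_z$.
\begin{itemize}
\item[A.] $\nu\{c_i<\epsilon\}\le C\sqrt\epsilon$ for all $i\ge1$.
\item[B.] If $|F|,|G|\le1$, $F$ depends on the times $\le m$ and $G$ on the times $\ge m+n$, then $|\nu(FG)-\nu(F)\mu(G)|\le C\vartheta^n$.
\end{itemize}
\end{lemma}
\begin{proof}
If $c_i<\epsilon$, then at collision $i$ the orbit is within $C\sqrt\epsilon$ of an endpoint of its homogeneous curve. So A follows from (II). For B, note that $F$ is constant on each curve of the family at time $m$, and apply (II) and (III).
\end{proof}

\section{Continuation of orbits and transversality}

Fix a unit vector of $\R^d$. From now on $s+h$, $\partial_s$ and $V_n'$ refer to this direction. An orbit satisfies the equations
$$F_i:=\langle q_i-q_{i-1},\mathbf n(\theta_i+\pi/2)\rangle=0 .$$
The function $F_i$ is smooth in $(\theta_{i-1},\theta_i,\theta_{i+1},s)$, with bounded derivatives, {\it even at tangencies}. Put $r_i=\partial_sF_i$. Since $\partial_\psi q_O=\rho\,\mathbf n(\psi+\pi/2)$, we get
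\begin{equation}\label{jacobi}
dF_i=r_i\,ds-b_{i-1}(d\theta_{i-1}+d\theta_i)-\tau_i\,d\theta_i-b_i(d\theta_i+d\theta_{i+1}).
\end{equation}
For a segment with flights $1,\dots,n$, let $M$ be the symmetric tridiagonal matrix with $M_{ii}=\tau_i+b_{i-1}+b_i$ and $M_{i,i+1}=b_i$.

\begin{lemma}\label{matrix}
We have $\tau_*\le M\le C$ and $|(M^{-1})_{ij}|\le C\vartheta^{|i-j|}$. Locally, $\theta_1,\dots,\theta_n$ are smooth functions of $\theta_0$, $y=\theta_{n+1}$ and $s$. Their derivatives of orders one and two are bounded by $C$, and
\begin{equation}\label{cramer}
|\partial_y\theta_i|+|\partial_y\partial_s\theta_i|\le C\vartheta^{n-i},\qquad |\partial_y\theta_1|=\frac{b_1\cdots b_n}{\det M}.
\end{equation}
The same holds for forward orbits of $\cS$, without the variable $\theta_0$.
\end{lemma}
\begin{proof}
Each diagonal entry exceeds the sum of the other entries of its row by at least $\tau_*$. This gives the bounds on $M$ and, by a Neumann series, those on $M^{-1}$. In particular $M^{-1}$ is bounded in the supremum norm. Apply the Implicit Function Theorem and differentiate the equations twice. The vector $M\partial_y\theta$ is $(0,\dots,0,-b_n)$, and therefore the $i$-th entry of $M\partial_y\partial_s\theta$ is $O(\vartheta^{n-i})$. This gives the inequality in Eq. (\ref{cramer}). The identity is Cramer's rule.
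\end{proof}

A dot will denote the derivative in $s$ with $\theta_0$ and $\theta_{n+1}$ fixed. Thus $\dot\theta=M^{-1}r$. The resolvent identity and Lemma \ref{matrix} give the following {\it stability} property.
\begin{quote}
If the coefficients $\tau_j,b_j,r_j$ with $|j-i|\le N$ change by at most $\epsilon$, and the others are changed or removed, then $(M^{-1})_{ii}$ and $\dot\theta_i$ change by $O(\epsilon+\vartheta^N)$.
\end{quote}
So these quantities converge exponentially as the ends of the segment recede. Call a function {\it local at $i$} if it is bounded by $C$ and, for every $N$, it is within $C\vartheta^N$ of a function of the times in $[i-N,i+N]$. By Lemma \ref{close} and stability, $A_i$, $b_i$, $\dot\theta_i$, $\dot A_i$, $\dot b_i$, $(M^{-1})_{ii}$ and $(M^{-1}\dot M)_{ii}$ are local at $i$. In particular $|\Gamma_j|\le C\vartheta^{|j|}$, by Lemma \ref{mix}.

For the forward orbit of $x\in\cS$ with $l$ flights, write $x=X_l(y,s)$, where $y=\theta_{l+1}$. The curves $s\mapsto X_l(y,s)$ are the {\it leaves of order $l$}. Let $v_l^+=\partial_sX_l$ be their slope, and put $G^+_l=(M^{-1})_{11}\in[c,C]$. Define $v_k^-$ and $G_k^-$ in the same way from the backward orbit, that is, from the opposite ray.

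Now join the two halves into one segment that passes the scatterer $O$ without colliding. Let $\theta$ be the direction of the tangent flight, and $z$ the signed distance from its line to $O$, positive when it misses $O$. Define
$$J_{k,l}(x,s)=\dot z .$$
Split the equation of the tangent flight as $F^-+F^+=0$, by inserting the point of $O$ whose tangent has direction $\theta$. Then $z=\pm F^+$. By Eq. (\ref{jacobi}), the two halves satisfy their own linear systems, with $-\dot F^+$ and $\dot F^+$ added to the first right-hand side. Hence $\dot\theta=v_l^+-G_l^+\dot F^+=v_k^-+G_k^-\dot F^+$, and
\begin{equation}\label{J}
J_{k,l}=\pm\frac{v_l^+-v_k^-}{G_l^++G_k^-},\qquad |\dot\theta-v_k^-|=G_k^-|J_{k,l}| .
\end{equation}
We omit the indices for the limits as $k,l\to\infty$. They exist for almost every $x$, and $|J_{k,l}-J|\le C\vartheta^{\min(k,l)}$.

\begin{definition}
The family is {\it transversal} at $s$, in the chosen direction, if $J(\cdot,s)$ is not zero almost everywhere on $\cS$.
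\end{definition}

By stability, $J$ is continuous at each $(x,s)$ whose orbit has no second tangency. So transversality is an open condition. Note also that $J$ is linear in the direction.

\section{Decomposition of the derivative}

For a segment with $n$ flights put $\beta_i=\dot b_i/b_i-(M^{-1}\dot M)_{ii}$, omitting the second term when $i=0$.

\begin{proposition}\label{formula}
Let $F$ be a polynomial in the values of $A$ on the flights $1,\dots,n$. Then $s\mapsto\int F\,d\tilde\mu_s$ is Lipschitz, and for almost every $s$
$$\partial_s\int F\,d\tilde\mu_s=\int\Big(\dot F+F\sum_{i=0}^n\beta_i\Big)d\tilde\mu_s+\sum_{i=1}^n\int_{\cS}J_{i,n-i+1}\,F^{(i)}\,dx .$$
Here $F^{(i)}(x)$ is the value of $F$ on the segment whose $i$-th flight is the tangent flight through $x$.
\end{proposition}
\begin{proof}
On regular segments, $(\theta_0,\theta_{n+1})$ are local coordinates. By Eq. (\ref{cramer}), $\tilde\mu$ has density $b_0\cdots b_n/\det M$ in these coordinates, and the logarithmic derivative of this density is $\sum\beta_i$. By a partition of unity, the formula holds without its last term for smooth functions whose support stays away from the nonregular segments.

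Let $\eta$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Let $z_{i,O}$ be the distance from flight $i$ to a scatterer $O\ne O_{i-1},O_i$. Apply the previous case to
$$F\prod_{i=0}^n\eta(\sin\delta_i/\epsilon)\prod_{i,O}\eta(z_{i,O}/\epsilon),$$
and let $\epsilon\to0$. The $\beta_i$ are integrable. Differentiating a factor of the first product contributes $O(\epsilon)$, because $\tilde\mu\{\sin\delta_i<\epsilon\}=O(\epsilon^2)$.

For the second product, use the invariance of $\tilde\mu$ and parametrize flight $i$ by $x\in\cS_z$ and $z=z_{i,O}$. In these coordinates the measure is $dx\,dz$. The kernel $\epsilon^{-1}\eta'(z/\epsilon)$ has integral one and concentrates at $z=0$, and almost every $x\in\cS$ has no second tangency. So these terms converge to the stated integrals over $\cS$. For fixed $n$ all the terms are bounded uniformly in $\epsilon$ and $s$, and we conclude by dominated convergence.
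\end{proof}

In particular the mean of $A$ is Lipschitz in $s$, and so is $V_n$. To differentiate $V_n$ at $s$, take
$$F=\sum_{j,k=1}^n(A_jA_k-\Gamma_{j-k}),$$
with the mean of $A$ and the $\Gamma_j$ frozen at their values at $s$. Since $\mu_s(F)=0$, we obtain $V_n'=\mathcal T_n+\mathcal W_n$, where
$$\mathcal T_n=\mu\Big(\dot F+F\sum_{i=0}^n\beta_i\Big),\qquad \mathcal W_n=\frac1{|\tilde\mu|}\sum_{i=1}^n\int_{\cS}J_{i,n-i+1}F^{(i)}dx .$$
Following \cite{dLS}, we call these the {\it Tame part} and the {\it Wild part}.

\begin{proposition}\label{tame}
$|\mathcal T_n|\le Cn$.
\end{proposition}

The proof is in Section \ref{sec_tame}. On the orbit through $x\in\cS$, let $A_0$ be the centered value of $A$ on the whole tangent flight. Let $A_k$ and $A_{-j}$ be its centered values $k$ flights later and $j$ flights earlier. For $j,k\ge1$ put
$$W_{j,k}(s)=\int_{\cS}J\,A_{-j}A_k\,dx .$$

\begin{proposition}\label{wild}
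$|\mathcal W_n|\le Cn\big(1+\sum_{j,k=1}^n|W_{j,k}|\big)$.
\end{proposition}

The central estimate of the paper is the following.

\begin{proposition}\label{key}
If the family is transversal at $s_0$, there is a ball $U\ni s_0$ such that for every $N$
$$\int_U|W_{j,k}(s)|\,ds\le C_N(j+k)^{-N}.$$
\end{proposition}

Propositions \ref{wild} and \ref{key} are proved in Section \ref{sec_wild}. The remaining parameters are handled by the next result, proved in Section \ref{sec_control}.

\begin{proposition}\label{flat}
If the family is not transversal at $s_0$, then for small $h$
$$\int_{\cS}|J(x,s_0+h)|\,dx\le C/\log^2|h|.$$
\end{proposition}

The constants in Propositions \ref{tame}, \ref{wild} and \ref{flat} do not depend on the direction.

\section{Proof of the differentiability of the diffusion matrix}

\begin{proof}[Proof of Theorem \ref{main}]
The exponential decay of $\Gamma_j$ gives $V_n=n\sigma^2-2\sum_{j\ge1}j\Gamma_j+O(\vartheta^n)$. Hence
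\begin{equation}\label{approx}
\sigma^2=\frac{V_n}n+O\Big(\frac1n\Big)=\frac{V_{2n}-V_n}n+O(\vartheta^n).
\end{equation}
By Propositions \ref{tame} and \ref{wild},
\begin{equation}\label{bound}
\frac{|V_n'|}n\le C\Big(1+\sum_{j,k=1}^n|W_{j,k}|\Big).
\end{equation}
Let $P_1$ be the open set of parameters at which the family is transversal in some direction. Let $P_0$ be the union of $P_1$ and the interior of $P\setminus P_1$. It is open and dense.

Take $s_0\in P_1$. Since $J$ is linear in the direction, $\R^d$ has a basis of transversal directions at $s_0$. The $W_{j,k}$ are bounded, so for each of these directions Proposition \ref{key} gives
$$\sum_{j,k}\|W_{j,k}\|_{L^p(U)}<\infty\quad\text{for all }p<\infty.$$
Thus $V_n/n$ is bounded in $W^{1,p}$ near $s_0$, and its uniform limit $\sigma^2$ belongs to $W^{1,p}$. In the interior of $P\setminus P_1$ all the $W_{j,k}$ vanish, and $\sigma^2$ is locally Lipschitz. This proves A.

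Take $s_0\in P\setminus P_1$, any direction, and a small $h$. Choose $n=O(\log(1/|h|))$ with $\vartheta^n\le|h|$. By Proposition \ref{flat}, $|W_{j,k}|\le C/\log^2|h|$ between $s_0$ and $s_0+h$. Eqs. (\ref{approx}) and (\ref{bound}) give
$$|\sigma^2(s_0+h)-\sigma^2(s_0)|\le C\vartheta^n+C|h|\Big(1+\frac{n^2}{\log^2|h|}\Big)\le C|h| .$$
This proves B.

A continuous function in $W^{1,p}$ with $p>d$ is differentiable almost everywhere \cite[Section 6.2]{EG}. On $P\setminus P_0$, statement B and Stepanov's theorem \cite[3.1.9]{Fe} give the same conclusion.

Finally, let $A=\langle q'-q,\xi\rangle$ with $\xi\in\R^2$. Then $\langle D\xi,\xi\rangle=\sigma^2/(2\bar\tau)$, where the mean free path $\bar\tau$ is $\pi$ times the area of the table divided by its perimeter \cite{CM}. This is a smooth function of $s$, and the statements for $D$ follow by polarization.
\end{proof}

\section{Controlling how the tangent orbits move}\label{sec_control}

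We study forward orbits of $\cS$. By time reversal the results also hold for backward orbits. Let $l$ be large, and put
$$L=\exp(l^{1/10}),\qquad K=\lceil l^{1/8}\rceil,\qquad\Theta=\lceil\exp(l^{1/4})\rceil .$$
A quantity is {\it negligible} if it is $O(l^{-N})$ for every $N$, uniformly in the other variables. For example, $1/L$ and $L^C\vartheta^K$ are negligible. We say that $x$ is {\it good} for $s$ if $c_1,\dots,c_l\ge1/L$. By Lemma \ref{mix}, the other points have negligible measure.

Write $v_l=v_l^+$, $w_l=\partial_s^2X_l$, $\Lambda_i=|\partial_x\theta_i|$ and
$$E_m=\log|\partial_yX_m|=-\log\Lambda_{m+1}.$$
If $M$ is the matrix of the first $i$ flights, then $\Lambda_i/\Lambda_{i+1}=b_i(M^{-1})_{ii}$ and $c\le(M^{-1})_{ii}\le(\tau_i+b_i)^{-1}$. So
\begin{equation}\label{exp}
1+c\le\Lambda_{i+1}/\Lambda_i\le C/c_i .
\end{equation}
Fix a value $\vartheta_0$ of $\vartheta$ that is valid in Lemmas \ref{close} and \ref{matrix}, and put
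$$H_m=\sum_{i\le m}\vartheta_0^{m-i}c_i^{-2}.$$

\begin{lemma}\label{tube}
Let $x=X_m(y,s)$.
\begin{itemize}
\item[A.] For fixed $s$, the segment continues as a regular segment to $|y'-y|\le c/H_m$. There $|\partial_yE_m|+|\partial_y\partial_sE_m|\le CH_m$.
\item[B.] Suppose $m\le l$ and $c_1,\dots,c_m\ge1/(2L)$. The segment continues to $|y'-y|,|s'-s|\le L^{-4}$, and there the first and second derivatives of $E_m$ are at most $L^3$. In particular, if
$$|h|\le L^{-4}\quad\text{and}\quad|x'-X_m(y,s+h)|\le L^{-5}/\Lambda_{m+1}(x,s),$$
then $(x',s+h)$ visits the same first $m$ scatterers as $(x,s)$, and its angles $\theta_1,\dots,\theta_{m+1}$ differ by $O(L^{-4})$.
\item[C.] If $c_1,\dots,c_l\ge1/(2L)$ at $x$, then for every $x'$ with $l$ regular flights
$$|v_l(x)-v_l(x')|+|w_l(x)-w_l(x')|\le L^C|x-x'|.$$
\end{itemize}
\end{lemma}
\begin{proof}
The continuation given by Lemma \ref{matrix} is a true orbit as long as the clearances stay positive. By that lemma, $c_i$ changes by at most $C\vartheta_0^{m-i}|y'-y|+C|s'-s|$. In both A and B this is less than $c_i/2$.

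Differentiate $E_m=\sum\log b_i-\log\det M$. Each derivative of $\log b_i$ of order at most two is $O(c_i^{-2})$, and $\partial_y$, $\partial_y\partial_s$ gain a factor $\vartheta_0^{m-i}$. The derivatives of $\log\det M$ are traces of products of $M^{-1}$ and derivatives of $M$. These matrices have bounded operator norms, so the traces are $O(m)$. The matrices $\partial_yM$ and $\partial_y\partial_sM$ have bounded trace norms, so the corresponding traces are $O(1)$. This proves A and the first assertion of B. On the square in B, $\Lambda_{m+1}$ varies by a factor $1+O(1/L)$, and the second assertion follows.

For C we may assume $|x-x'|\le L^{-7}$, since $v_l$ and $w_l$ are bounded. Let $m\le l$ be maximal with $\Lambda_{m+1}(x)|x-x'|\le L^{-5}$. By B, both points lie in the image of the same branch $X_m$. Along their leaves of order $l$ we have $X_l=X_m(\theta_{m+1},s)$, so
\begin{equation}\label{chain}
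v_l=\partial_sX_m+\dot\theta_{m+1}\,\partial_yX_m,\qquad w_l=\partial_s^2X_m+O(L^C/\Lambda_{m+1}).
\end{equation}
By B, $\partial_sX_m$ and $\partial_s^2X_m$ are $L^C$-Lipschitz in $x$ on this branch. If $m=l$ the other terms are absent. If $m<l$, Eq. (\ref{exp}) gives $1/\Lambda_{m+1}\le CL^6|x-x'|$, which bounds them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Take $l=\lceil|\log|h||^{1/2}\rceil$. Suppose that $x$ and the opposite ray are good for $s_0$. Then $\Lambda_{l+1}\le(CL)^l\le|h|^{-1/2}$ in both directions, and Lemma \ref{tube}.B applies with $x'=x$. By stability,
$$J(x,s_0+h)-J(x,s_0)=O(L^{-4}+\vartheta^l).$$
Since $J(\cdot,s_0)=0$, the integral is negligible. In particular it is $O(l^{-4})$.
\end{proof}

Until the end of the proof of Proposition \ref{key}, the family is transversal at $s_0$, and $s$ stays in a small neighborhood of $s_0$. For a bi-infinite orbit let $\xi_i=-\log(b_i(M^{-1})_{ii})$, where $M$ is the matrix of the flights up to $i$. The Lyapunov exponent $\mu_s(\xi_0)$ is positive. It is continuous in $s$, by stability and dominated convergence. Let $\chi$ be its value at $s_0$, and put
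$$R=e^{\chi l/20}.$$
A good point is {\it typical} if $|\log\Lambda_m-\chi m|\le\frac12\log R$ for all $m\le l+1$.

\begin{lemma}\label{typical}
The points that are not typical have negligible measure.
\end{lemma}
\begin{proof}
At good points the first $K$ terms $\log(\Lambda_{i+1}/\Lambda_i)$ add up to $o(l)$. For $i>K$, such a term is within $O(L\vartheta^K)$ of a function of the times in $[i-K,i+K]$. This function is obtained by truncating $b_i$ at the level $c/L$. It is bounded by $C\log L$, and its $\mu$-mean is $\mu_s(\xi_0)+o(1)$.

Center these functions and split the indices into $3K$ arithmetic progressions. By Lemma \ref{mix}.B, each fixed moment of a sum over one progression equals that of a sum of independent terms, up to a negligible error. So every partial sum has $L^{2p}$ norm at most $C_p\sqrt{Kl}\log L\le C_pl^{2/3}$. Apply Markov's inequality with $p$ large, and take $s$ so close to $s_0$ that $|\mu_s(\xi_0)-\chi|<\chi/100$.
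\end{proof}

The next lemma uses the time at which a small arc has almost reached macroscopic size. It plays the role of the time $N(t,h)$ in \cite{dLS}.

\begin{lemma}\label{arc}
Let $I\subset\cS$ be an arc with $R^{-19}\le|I|\le R^{-12}$ that contains a typical point. There is $m(I)\in[l/2,39l/40]$ such that
$$L^{-7}\le\Lambda_{m(I)+1}|I|\le1\quad\text{on }I.$$
If $|G|\le1$ depends on the times $\ge m(I)+K$, then $|I|^{-1}\int_IG\,dx-\mu(G)$ is negligible.
\end{lemma}
\begin{proof}
Let $m=m(I)$ be maximal with $\Lambda_{m+1}|I|\le L^{-5}$ at the typical point. Typicality gives the range of $m$. Eq. (\ref{exp}) and Lemma \ref{tube}.B give the bounds on $I$.

At each collision up to $m$, the image of $I$ has length $O(L^{-5})$. It lies where the homogeneity strips have width at least $cL^{-3/2}$, so it is cut at most once. Therefore the normalized measure on $I$ becomes, at time $m$, a standard family with at most $l+1$ curves and $Z\le ClL^7$. Apply (III).
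\end{proof}

We now show that the slope of the leaves is far from affine at every scale. Write
$$\Delta_t^2v(x)=v(x+2t)-2v(x+t)+v(x).$$

\begin{lemma}\label{rough}
Let $I$ be as in Lemma \ref{arc}, and suppose that the proportion of good points in $I$ is at least $1-1/l$. There is $t$, with $|I|\Theta^{-1/2}\le|t|\le|I|/L$, such that $|\Delta^2_tv_l(x)|\ge|t|$ for a proportion at least $l^{-1/4}$ of the points $x\in I$.
\end{lemma}
\begin{proof}
Choose a ray $x_*\in\cS$, tangent to $O$, whose orbit for $s_0$ has no second tangency and has $J(x_*,s_0)\ne0$. By Eq. (\ref{J}), the number $\gamma=|\dot\theta-v^-|$ at $(x_*,s_0)$ is positive.

Consider an orbit segment whose $m$-th flight is far from both ends, starts on the same scatterer as the tangent flight through $x_*$, and lies on a line close to it. If this line misses $O$, stability shows that $\dot\theta_m$ is close to $\dot\theta(x_*,s_0)$. If it hits $O$, then $b_m$ is small and the linear system almost decouples, so $\dot\theta_m$ is close to $v^-(x_*,s_0)$. Fix neighborhoods of the line and of $s_0$ in which both errors are below $\gamma/10$. Let $I_*$ be a small arc around $x_*$, well inside this neighborhood.

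By Lemma \ref{mix}.A, applied in reversed time, the distortion sum $H$ along the infinite past of a ray of $\cS_z$ satisfies $\int H^{1/5}dx\le C$. So there is $H_*\ge1$ such that $H\le H_*$ on half of $I_*$, for every small $z$. Now fix a small $\kappa>0$, depending on $H_*$ and $\gamma$, and put $m=m(I)+2K$.

Let $\mathcal E$ be the set of bi-infinite orbits such that $H_{m-1}\le H_*$ and flight $m$ passes $O$ at a distance $z\in[\kappa,2\kappa]$, along a ray of $I_*$. Then $\mu(\mathcal E)\ge c\kappa$. Let $\mathcal E'$ be the set of orbits that hit the same scatterers as some orbit of $\mathcal E$ at the times in $[m-K,m+K]$. By Lemma \ref{arc}, a proportion at least $c\kappa$ of the points of $I$ are good and belong to $\mathcal E'$. Take such a point $x$.

By Lemma \ref{close}, flight $m$ of $x$ misses $O$ at a distance less than $3\kappa$. We claim that $H_{m-1}(x)\le5H_*$. For $m-i\le K/2$, the clearance $c_i$ of the comparison orbit is at least $c\vartheta_0^{K/4}$, and that of $x$ differs from it by $O(\vartheta_0^{K/2})$. So the two are within a factor $2$. The other terms add up to $O(L^2\vartheta_0^{K/2})$, because $x$ is good. The claim follows.

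Apply Lemma \ref{tube}.A to the branch $X_{m-1}$, with $y=\theta_m$. By Eqs. (\ref{jacobi}) and (\ref{exp}), the signed distance from the line of flight $m$ to $O$ has $y$-derivative at least $\tau_*/2$ in modulus. So we can choose $t=\pm2^{-j}$, with
$$12\kappa/\tau_*\le|t|\Lambda_m(x)\le24\kappa/\tau_*,$$
such that $x+t$ and $x+2t$ lie in this branch and their $m$-th flights hit $O$. By Eq. (\ref{chain}),
$$v_l=\partial_sX_{m-1}+\dot\theta_m\,\partial_yX_{m-1}.$$
The $x$-derivative of the first term is $\partial_sE_{m-1}$, which oscillates by $O(H_*\kappa)$ between $x$ and $x+2t$. So the first term has second difference $O(H_*\kappa|t|)$. In the second term $|\Delta_t^2\dot\theta_m|\ge6\gamma/10$, while $\partial_yX_{m-1}$ varies by a factor $1+O(H_*\kappa)$. For $\kappa$ small we conclude that
$$|\Delta_t^2v_l(x)|\ge\frac{\gamma}{2\Lambda_m(x)}-CH_*\kappa|t|\ge|t| .$$

By Eq. (\ref{exp}) and Lemma \ref{arc},
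$$(1+c)^{2K-1}L^{-7}\le\Lambda_m(x)|I|\le(CL)^{2K}.$$
So $t$ lies in the stated range, and it takes $O(K\log L)=o(l^{1/4})$ values. One of these values serves a proportion at least $l^{-1/4}$ of $I$.
\end{proof}

Put $\epsilon=R^{-12}$. Here and below we suppress the rounding needed to tile circles by arcs of a given length. For $(x,u,u')\in\cS\times[-\epsilon,\epsilon]^2$ write
$$x_1=x,\quad x_2=x+u,\quad x_3=x+u',\quad x_4=x+u+u',$$
$$\Phi=v_l(x_1)-v_l(x_2)-v_l(x_3)+v_l(x_4).$$
For the normalized Lebesgue measure on this space, each $x_i$ is uniformly distributed on $\cS$.

\begin{lemma}\label{anti}
For each $s$, the set $\{|\Phi|<R^{-13}\}$ has negligible normalized measure.
\end{lemma}
\begin{proof}
Let $Y$ be the part of this set where $x_1,\dots,x_4$ are good. Consider nested grids of cubes of side $\epsilon_j=\epsilon\Theta^{-j}$, for all $j$ with $\epsilon_j\ge R^{-13}$. There are at least $cl^{3/4}$ such levels. Let $Y_j$ be the union of the cubes of level $j$ that meet $Y$. By Lemma \ref{tube}.C,
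$$|\Phi|\le L^C\epsilon_{j+1}\quad\text{almost everywhere on }Y_{j+1}.$$

Let $Q$ be a cube of level $j$ whose projection $I$ to $\cS$ satisfies the hypotheses of Lemma \ref{rough}. By Lemma \ref{typical} and Markov's inequality, the other cubes have negligible total measure. Let $t$ be given by Lemma \ref{rough}. Translation by $(t,-t,0)$ fixes $x_2$ and $x_4$, and translation by $(t,0,-t)$ fixes $x_3$ and $x_4$. So the mixed difference of $\Phi$ along these two vectors is $\Delta_t^2v_l(x_1)$. Whenever this is at least $|t|$ in modulus, $|\Phi|\ge|t|/4$ at one of the four points involved.

Since $|t|\le\epsilon_j/L$, it follows that $|\Phi|\ge|t|/4$ on a proportion at least $l^{-1/4}/5$ of $Q$. These points are outside $Y_{j+1}$, because $|t|\ge\Theta^{1/2}\epsilon_{j+1}$. Therefore
$$|Y_{j+1}|\le(1-l^{-1/4}/5)|Y_j|+\text{negligible}.$$
Iterating gives $|Y|\le\exp(-c\sqrt l)+\text{negligible}$.
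\end{proof}

\section{Estimates for the Wild part}\label{sec_wild}

\begin{proof}[Proof of Proposition \ref{wild}]
Call a bounded function on $\cS$ a {\it weight} if, for each $N$, it is within $C\vartheta^N$ of a step function with at most $C^N$ steps. By (I), at most $C^N$ intervals are needed to make the first $2N$ forward and backward flights regular. On each of them the first $N$ flights vary by $O(\vartheta^N)$. By stability, $J_{k,l}$ and $J_{k,l}A_0$ are weights.

Apply Lemma \ref{mix}.B to each step, with $N$ a small multiple of $n$. This shows that the lemma also holds for $\nu=u\,dx$, for any weight $u$. We deduce that
\begin{equation}\label{oneside}
\Big|\int_{\cS}u\,(A_jA_k-\Gamma_{k-j})\,dx\Big|\le C\vartheta^k\qquad(0\le j\le k).
\end{equation}
Indeed, if $j\ge k/2$, then $A_jA_k$ is exponentially close to a function of the times $\ge k/4$. If $1\le j<k/2$, there is a gap of order $k$ between $A_j$ and $A_k$, the mean of $A_k$ is zero, and $\Gamma_{k-j}=O(\vartheta^k)$. If $j=0$, we absorb $A_0$ into the weight. The same estimate holds for negative indices.

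The $i$-th term of $|\tilde\mu|\mathcal W_n$ is
$$\sum_{j,k=1-i}^{n-i}\int_{\cS}J_{i,n-i+1}(A_jA_k-\Gamma_{j-k})\,dx .$$
By Eq. (\ref{oneside}), the pairs with $jk\ge0$ contribute $O(1)$. So do the constants $\Gamma_{j-k}$ with $jk<0$. There remains $2\int J_{i,n-i+1}S^-S^+dx$, where $S^-$ and $S^+$ are the sums of the $A_j$ over the negative and the positive indices.

Eq. (\ref{oneside}) with $u=1$ gives $\int|S^-S^+|\,dx\le C\sqrt{in_i}$, where $n_i=n-i+1$. So replacing $J_{i,n_i}$ by $J$ costs in total
\begin{equation}\label{replace}
C\sum_i\vartheta^{\min(i,n_i)}\sqrt{in_i}=O(\sqrt n).
\end{equation}
After this replacement the remaining term is twice a sum of distinct $W_{j,k}$ with $j,k\le n$.
\end{proof}

Let $f(x,s)$ be the centered value of $A$ on flight $l$ of the forward orbit of $x$. We measure its local Fourier uniformity by the box norm of Gowers \cite{Go}. Put
$$\mathcal Q(x,s)=\mathop{\rm avg}_{u_0,u_1,u_0',u_1'\in[0,\epsilon]}\ \prod_{a,b\in\{0,1\}}f(x+u_a+u'_b,s)\ge0 .$$
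Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{cs}
\Big|\mathop{\rm avg}_{u,u'\in[0,\epsilon]}f(x+u+u',s)\,g_1(u)g_2(u')\Big|\le\sup|g_1|\,\sup|g_2|\;\mathcal Q(x,s)^{1/4}.
\end{equation}
Let $U$ be a ball around $s_0$ such that the lemmas of Section \ref{sec_control} hold on a slightly larger ball.

\begin{lemma}\label{uniform}
$\int_U\int_{\cS}\mathcal Q\,dx\,ds$ is negligible.
\end{lemma}
\begin{proof}
The integral equals $\int\Pi\,d\omega$, where $\Pi=f(x_1,s)\cdots f(x_4,s)$, $x_4=x_2+x_3-x_1$, and
$$d\omega=1_U(s)\,\varpi(x_2-x_1)\varpi(x_3-x_1)\,dx_1dx_2dx_3ds .$$
Here $\varpi$ is the triangular probability density on $[-\epsilon,\epsilon]$. We will move three of the points along their leaves, so that only the fourth factor changes.

For a good point $x_i$ and $0\le h\le R^{-5}$, let $x_i(h)$ be the point at parameter $s+h$ on its leaf of order $l$. Along the leaf the clearances stay above $1/(2L)$, and $f$ changes by $O(h)$. By Lemma \ref{tube}.C and Gronwall's inequality, distances between good points change by a factor $1+O(L^Ch)$.

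Let $\Psi_h$ move $x_1,x_2,x_3$ in this way, and $s$ to $s+h$. It is injective, since the leaves are integral curves of a vector field. Its Jacobian is $1+O(L^3h)$, by Lemma \ref{tube}.B. So $\Psi_h$ maps the restriction of $\omega$ to good triples to a measure whose total variation distance from $\omega$ is negligible. Up to a negligible error, $\int\Pi\,d\omega$ is therefore
\begin{equation}\label{moved}
\int f(x_1,s)f(x_2,s)f(x_3,s)\ \mathop{\rm avg}_{0\le h\le R^{-5}}f(\hat x(h),s+h)\ d\omega,
\end{equation}
where $\hat x(h)=x_2(h)+x_3(h)-x_1(h)$ and the integral is over good quadruples.

By Taylor's formula and Lemma \ref{tube}.C for $w_l$,
$$\hat x(h)=x_4(h)-h\Phi+O(L^Ch^2\epsilon).$$
Put $x_5=x_4-h\Phi$, and suppose that $x_5$ is typical for $s$. Since $|\Phi|\le L^C\epsilon$, its leaf satisfies $x_5(h)=x_4(h)-h\Phi+O(L^Ch^2\epsilon)$ as well. Thus
$$|\hat x(h)-x_5(h)|\le L^CR^{-22},\qquad\text{while}\qquad\Lambda_{l+1}(x_5)\le R^{21}.$$
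Lemma \ref{tube}.B now gives
$$f(\hat x(h),s+h)=f(x_4-h\Phi,s)+O(1/L).$$

The proportion of $h$ for which $x_5$ is not typical is bounded by the Hardy--Littlewood maximal function, at $x_4$, of the indicator of the nontypical set. Its integral is negligible, by Lemma \ref{typical} and the $L^2$ maximal inequality.

So the average in Eq. (\ref{moved}) can be replaced by the average of $f(\cdot,s)$ over an arc with endpoint $x_4$ and length $R^{-5}|\Phi|$. By Lemma \ref{anti}, this length is at least $R^{-18}$ outside a set of negligible $\omega$-measure. Let $\bar f$ be the function obtained by averaging $f(\cdot,s)$ over the arcs of a grid of length $R^{-19}$. Since $f$ is local at $l$ and centered, Lemmas \ref{typical} and \ref{arc} show that $\|\bar f\|_{L^2}$ is negligible. Our average is at most $O(1/R)$ plus the maximal function of $\bar f$ at $x_4$. Hence its integral is negligible.
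\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Time reversal preserves $J$ and the class of observables, so we may assume $j\le k$. Put $l=k+1$. Then $A_k=f$, and we write $f^-=A_{-j}$.

Fix $s\in U$ and put $\epsilon'=L^2\epsilon$. Tile $\cS$ by arcs $I$ of length $\epsilon'$. Discard the arcs that contain no point which is typical in both time directions. Their total length is negligible. In each other arc choose such a point $x_I$, and let $J_I$ and $v_I^\pm$ be the values of $J_{l,l}$ and $v_l^\pm$ at $(x_I,s)$. Let $0\le h\le\epsilon'$.

Apply Lemma \ref{tube}.B in both time directions with $m=\lfloor l/2\rfloor$. This is allowed because $\Lambda_{m+1}\epsilon'\le CL^2R^{-3/2}$. By stability,
$$J(x,s+h)=J_I+O(1/L)\qquad(x\in I).$$
Next, let $x'$ be typical and within $C\epsilon'$ of $x_I$. By Lemma \ref{tube}.C, its leaf passes within $L^CR^{-24}$ of $x'+hv_I^+$. Since $\Lambda_{l+1}(x')\le R^{21}$, Lemma \ref{tube}.B gives
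$$f(x'+hv_I^+,s+h)=f(x',s)+O(1/L).$$
The same holds for $f^-$ and $v_I^-$. The arcs $I-hv_I^\pm$ have bounded overlap, so the nontypical points contribute a negligible amount.

Let $\varphi(h)$ be the sign of $W_{j,k}(s+h)$. Up to a negligible error, we have shown that
$$\mathop{\rm avg}_{0\le h\le\epsilon'}|W_{j,k}(s+h)|=\sum_I|I|\,J_I\,B_I,$$
where
$$B_I=\mathop{\rm avg}_{x\in I,\ 0\le h\le\epsilon'}\varphi(h)\,f(x-hv_I^+,s)\,f^-(x-hv_I^-,s).$$

If $|v_I^+-v_I^-|<1/L$, then $|J_I|\le C/L$ by Eq. (\ref{J}). Otherwise, for $u,u'\in[0,\epsilon]$ put $t=u'/(v_I^--v_I^+)$, and translate $(x,h)$ by $(u+tv_I^-,t)$. This vector has length $O(\epsilon'/L)$, so $B_I$ changes by $O(1/L)$. The integrand becomes
$$\varphi(h+t)\;f(x-hv_I^++u+u',s)\;f^-(x-hv_I^-+u,s).$$
Its first factor does not depend on $u$, and its last factor does not depend on $u'$. Averaging over $u,u'$ and using Eq. (\ref{cs}), we get
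$$|B_I|\le C\mathop{\rm avg}_{x,h}\mathcal Q(x-hv_I^+,s)^{1/4}+O(1/L).$$
Summing over $I$,
$$\mathop{\rm avg}_{0\le h\le\epsilon'}|W_{j,k}(s+h)|\le C\int_{\cS}\mathcal Q(x,s)^{1/4}dx+\text{negligible}.$$
Integrate over $s\in U$, and apply H\"older's inequality and Lemma \ref{uniform}.
\end{proof}

\section{Estimates for the Tame part}\label{sec_tame}

\begin{proof}[Proof of Proposition \ref{tame}]
We have $\mu(\dot F)=2\sum_{j,k}\mu(A_j\dot A_k)$. Both factors are local and $A_j$ is centered. By Lemma \ref{mix}.B each term is $O(\vartheta^{|j-k|})$, so $\mu(\dot F)=O(n)$. It remains to prove that
\begin{equation}\label{triple}
\big|\mu\big(\beta_i(A_jA_k-\Gamma_{j-k})\big)\big|\le C\vartheta^N,\qquad N=\max(|j-i|,|k-i|),
\end{equation}
since the sum of these bounds over $i,j,k$ is $O(n)$.

Replace $1/b_i$ in $\beta_i$ by $1/\max(b_i,e^{-\alpha N})$, with $\alpha>0$ small. The density of $\mu$ is proportional to $b_i$, so the error in $L^1(\mu)$ is $O(e^{-\alpha N})$. The truncated function is $e^{2\alpha N}$ times a function local at $i$.

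One of the indices $i,j,k$ lies to the left or to the right of the other two, at distance at least $N/2$ from both. Approximate the three factors by functions of the times within $N/8$ of their indices, and apply Lemma \ref{mix}.B. If the isolated index is $i$, the factor $A_jA_k-\Gamma_{j-k}$ has mean zero. If it is $j$ or $k$, the corresponding factor $A_j$ or $A_k$ has mean zero, and $\Gamma_{j-k}=O(\vartheta^{N/2})$. In every case the total error is $O(e^{-\alpha N}+e^{2\alpha N}\vartheta^{N/8})$. For small $\alpha$ this proves Eq. (\ref{triple}).
\end{proof}

\section{The graph of the diffusion matrix is countably rectifiable}

\begin{proof}[Proof of Corollary \ref{cor}]
A function that is differentiable almost everywhere agrees with a $C^1$ function outside a set of arbitrarily small measure \cite[3.1.15--3.1.16]{Fe}. Now let $d=1$. By Theorem \ref{main}.A, $D$ is locally absolutely continuous on $P_0$. By Theorem \ref{main}.B, its restriction to $P\setminus P_0$ is locally Lipschitz, and so it has locally a Lipschitz extension. Both parts of the graph are therefore covered by countably many rectifiable curves.
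\end{proof}

The proof also identifies the derivative. In the next statement, $\dot A_0$ and $\beta_0$ are computed on the bi-infinite orbit.

\begin{cor}
For almost every $s$ at which the family is transversal,
\begin{align*}
\partial_s\sigma^2={}&2\sum_{j\in\mathbb Z}\mu(A_j\dot A_0)+\sum_{j,k\in\mathbb Z}\mu\big(\beta_0(A_jA_k-\Gamma_{j-k})\big)\\
&+\frac1{|\tilde\mu|}\sum_{j,k\in\mathbb Z}\int_{\cS}J\,(A_jA_k-\Gamma_{j-k})\,dx,
\end{align*}
and the three series converge absolutely.
\end{cor}
\begin{proof}
Up to the error in Eq. (\ref{replace}), $V_n'/n$ is an average over $i$ of finite versions of these series. By stability, their terms converge to the displayed ones as $i$ and $n-i$ tend to infinity. The proofs of Propositions \ref{tame} and \ref{wild}, together with Proposition \ref{key}, give a summable majorant for almost every $s$. So $V_n'/n$ converges almost everywhere to the right-hand side. By Eq. (\ref{bound}) it also converges in $L^1_{loc}$, and we conclude with Eq. (\ref{approx}).
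\end{proof}

\begin{remark}
We do not prove that $D$ is differentiable at every parameter, nor that it is absolutely continuous across $P\setminus P_0$. The average over $s$ is used only in Proposition \ref{key}. A pointwise version of that proposition would have to use some special property of $\cS$, since on the curve of perpendicular collisions the past is exactly the reverse of the future.
\end{remark}

\end{document}
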